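\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Elastic waves in polyhedral cones]{Asymptotic completeness for elastic waves in polyhedral cones and junctions}
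\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the elastic wave equation in a body which, outside a ball, consists of finitely many polyhedral cones of homogeneous isotropic materials, with welded, sliding, free or clamped faces. We prove asymptotic completeness in every dimension, with no restrictions on the angles or on the materials. In three dimensions, this says that every finite energy solution orthogonal to the eigenfunctions splits for large times into P and S body waves, surface waves of Rayleigh or Stoneley type on the faces, and waves guided by the edges. Those waves carry all of the energy, and the scattering operator between them is unitary.
\end{abstract}

\maketitle

\section{Introduction}
This paper describes the large time behavior of elastic waves in unbounded bodies with edges and corners. Let finitely many polyhedral cones in $\R^n$, $n\ge2$, with a common vertex, be filled with homogeneous isotropic materials. Two neighboring cones may be welded, slide along each other, or be separated by a crack. The exterior faces may be free or clamped. Inside a fixed ball, we allow the shape to be different and the material to be rough and anisotropic. Examples are a wedge, an octant, a half-space cut by a fault, and a solid with a quarter-plane crack. The displacement solves
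\begin{equation}\label{eq}
\rho u_{tt}=\Div\sigma(u),
\end{equation}
where $\rho$ is the density and $\sigma(u)$ is the stress.

When $n=3$, there are three evident ways for energy to go to infinity. It can travel inside a cone as a P or an S wave, along a face as a surface or interface wave, or along an edge. On its way, a wave may be reflected, transmitted and converted repeatedly. It may also graze a face or an edge for a long time and shed head waves. The problem of \emph{asymptotic completeness} is to show that the evident channels are the only ones.

We solve this problem in Theorem~\ref{thm} and Corollary~\ref{cor}. For each open cone, face, edge, etc., denoted by $S$, let $y$ be the variable along $S$, and let $\cC_S$ be the set of the speeds of the waves guided by $S$. Then every finite energy solution orthogonal to the eigenfunctions satisfies
\begin{equation}\label{intro}
u_t(t)=\re\sum_S\sum_{c\in\cC_S}\one_S\,e^{-itc|D_y|}g_{S,c}+o(1)\quad\text{in $L^2$, as $t\to\infty$}.
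\end{equation}
Here $g_{S,c}$ is a superposition of guided waves of speed $c$ with wave vectors in $S$, and $\one_S$ is the restriction to the cones adjacent to $S$. The $g_{S,c}$ are unique, they can be prescribed arbitrarily, and their energies add up to that of $u$. If the body is exactly conical, there are no eigenfunctions. We assume nothing about embedded guided waves or threshold resonances.

Scattering theory for elasticity is well developed when there are no edges extending to infinity. Bounded obstacles were treated by Shibata and Soga \cite{ShSo}. For a locally perturbed half-space, where the Rayleigh channel appears, we refer to \cite{DG,KKS,IKW}. Shimizu \cite{Sh} proved completeness for locally perturbed plane stratified media. In those works the unperturbed problem is solved by the Fourier transform and an ordinary differential equation. This is no longer possible for a wedge. Time harmonic diffraction by a two-dimensional elastic wedge was shown to be well posed by Croisille and Lebeau \cite{CL} for an immersed wedge, and by Kamotski and Lebeau \cite{KL} for a free one. Existence of edge waves for certain angles is due to Kamotskii \cite{K} and to Zavorokhin and Nazarov \cite{ZN}. For scalar equations, limiting absorption with conical interfaces was studied in \cite{E,Kad}, and radiation conditions for networks of open waveguides are obtained by many-body methods in \cite{EMQV}. We know of no earlier completeness theorem for a three-dimensional elastic cone with a vertex, even for the homogeneous octant.

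The geometry is that of the quantum $N$-body problem, for which completeness was proved by Sigal and Soffer \cite{SS}. We follow the scheme of Yafaev's proof \cite{Y}, which builds on \cite{DS,G}: the commutator with the gradient of a convex function $m$, adapted to the faces and the edges, gives a radiation estimate, and Kato's theory of smooth operators does the rest. For the Laplacian, that commutator is the manifestly non-negative form $m''(\nabla u,\nabla\bar u)$. For more general kinetic energies the Mourre estimate is known in many cases, see \cite{D}, but this positivity is lost. In elasticity, the commutator contains indefinite terms coupling P, S and evanescent waves. They are of the same order as the main term.

Our main step is to recover the positivity. We do not compute any reflection coefficients. As in the energy flux argument for Knott's equations at a smooth interface, see \cite{SUV}, we use the symmetries and the sign of a flux instead. By rotational invariance, the energy flux along $S$ is a scalar form $\Phi$ times the tangential wave vector, up to a commutator. By dilation invariance, $\Phi=c^2$ on a normalized guided wave of speed $c$. An induction over the strata then shows that $\Phi$ is positive on all approximate solutions, including those at the critical angles. This replaces the positivity of $m''(\nabla u,\nabla \bar u)$ except near normal incidence, which we treat by a separate commutator.

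The flux is studied in Section~\ref{sec_flux}, the convex functions are constructed in Section~\ref{sec_adm}, and the radiation estimate is proved in Section~\ref{sec_rad}. Section~\ref{sec_ac} contains the completeness theorem.

\section{Preliminaries}

\subsection{The elastic system}\label{sec_med}
A \emph{fan} is a finite partition of $\R^n$ into relatively open convex polyhedral cones, called \emph{strata}, such that the relative interior of each face of the closure of a stratum is a stratum. We write $S\le T$ if $S\subset\bar T$. Strata of dimension $n$ are \emph{cells}, and those of dimension $n-1$ are \emph{faces}.

In a \emph{conical medium}, each cell of a fan is either empty or filled with a material with constant density $\rho>0$ and constant Lam\'e parameters, $\mu>0$, $n\lambda+2\mu>0$. The stress is $\sigma(u)=\lambda(\Div u)\,\mathrm{Id}+2\mu e(u)$, where $e(u)$ is the symmetric part of $\nabla u=(\partial_ju_i)$. Let $\Omega$ be the union of the filled cells, so that $H^1(\Omega;\C^n)$ consists of cellwise $H^1$ functions. For each face $F$ we fix a subspace $\mathcal B_F\subset\C^n\times\C^n$, invariant under conjugation and under the orthogonal maps fixing the normal to $F$. The energy space $\cV$ consists of those $u\in H^1(\Omega;\C^n)$ whose two traces on each $F$ satisfy $(u_+,u_-)\in\mathcal B_F$; the trace from an empty cell is zero. The conditions on the tractions are the natural ones. Welded contact, sliding contact, cracks, and free and clamped boundaries are all of this type. Non-convex cones are obtained by welding cells of the same material.

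A \emph{medium} is given by an open set $\Omega\subset \R^n$, a density and a stiffness tensor which are real, measurable, bounded and uniformly positive, with the usual symmetries, and a closed space $H^1_0(\Omega)\subset\cV\subset H^1(\Omega)$. We require the following.
\begin{itemize}
\item[(i)] $\cV$ is preserved by conjugation and by multiplication by bounded Lipschitz functions on $\R^n$.
\item[(ii)] In $|x|>1$, the set $\Omega$, the coefficients, and the elements of $\cV$ supported there are those of a conical medium.
\item[(iii)] Korn's inequality $\|\nabla u\|\le C(\|e(u)\|+\|u\|)$ holds on $\cV$, and the restriction from $\cV$ to $L^2$ of any ball is compact.
\end{itemize}
Conical media satisfy (iii), since a cell is either $\R^n$ or lies above a Lipschitz graph, see \cite{N}. By scaling, they even satisfy
\begin{equation}\label{korn}
\|\nabla u\|\le C\|e(u)\|.
\end{equation}

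Let $\cH=L^2(\Omega,\rho\,dx;\C^n)$, with inner product linear in the first argument. Let $L\ge0$ be the self-adjoint operator of the form
\[
a(u,v)=\int_\Omega\sigma(u):\overline{\nabla v}\,dx,\qquad u,v\in\cV .
\]
Set $\Lambda=\sqrt L$, denote its spectral measure by $E$, and write $u(t)=e^{-it\Lambda}u$. We use the norm $\|u\|_1^2=a(u,u)+\|u\|^2$ on $\cV$, its dual norm $\|\cdot\|_{-1}$, and the notation
\[
\bu=(u,\nabla u),\qquad r=|x|,\qquad \|u\|_*=\|\jx^{-1}u\|_1,\qquad \varrho(u)=\|(L-\tau^2)u\|_{-1}.
\]
We have $|a(w,w)-\tau^2\|w\|^2|\le\varrho(w)\|w\|_1$. Therefore, for $\tau$ in a compact interval $I\subset(0,\infty)$,
\begin{equation}\label{ell}
\|w\|_1\le C_0(\|w\|+\varrho(w)),\qquad \|w\|_1^2\le C_0\big(a(w,w)+\varrho(w)^2\big),
\end{equation}
with $C_0$ depending on $I$ only. For real bounded Lipschitz $b$ we also have Caccioppoli's identity
\begin{equation}\label{cacc}
a(bu,bu)=\re a(u,b^2u)+O\big(\||\nabla b|u\|^2\big).
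\end{equation}
By \eqref{cacc} and (iii), if $b$ is bounded and tends to zero at infinity, then $u\mapsto b\bu$ is compact from $D(L)$ to $L^2$. In particular,
\begin{equation}\label{locdec}
\|b\,\bu(t)\|\to0\quad\text{as $t\to\infty$, for $u\in D(L)\cap\cH_{\rm ac}$}.
\end{equation}

\subsection{Tangent media and guided waves}\label{sec_tan}
Let $S\ne\{0\}$ be a stratum. We always write $Y$ for its linear span, $Z=Y^\perp$, and $x=(y,z)\in Y\times Z$. The \emph{star} $\cO_S=\bigcup_{T\ge S}T$ is an open cone, and $\cO_S\cap Y=S$. The cones $T+Y$ with $T\ge S$ form a fan. With the inherited materials and face conditions they define the \emph{tangent medium} at $S$, whose objects carry the subscript $S$. It is conical, it is invariant under translations along $Y$, and it agrees with the given medium in $\cO_S\cap\{r>1\}$. We identify functions supported there, and we denote by $\one_S:\cH_S\to\cH$ the multiplication by the characteristic function of that set.

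The Fourier transform in $y$ turns $a_S$ into forms $a_S(\eta)$, $\eta\in Y$, obtained by replacing $\nabla w$ by $iw\otimes\eta+\nabla_zw$. They act on functions of $z$, and their domain does not depend on $\eta$. Let $L_S(\eta)$ be the corresponding operators; when $S$ is a cell, they are matrices. We use $\|\cdot\|_{\pm1}$ and $\varrho$ in each fiber as well, and their squares integrate to the squares of the global ones. By \eqref{korn}, there is $c_0>0$ such that
\begin{equation}\label{c0}
L_S(\eta)\ge c_0^2|\eta|^2\quad\text{for all $S$}.
\end{equation}
Orthogonal maps of $Y$ and dilations in $z$ show that the operators $|\eta|^{-2}L_S(\eta)$, $\eta\ne0$, are unitarily equivalent. Let $\cC_S\subset[c_0,\infty)$ be the countable set of the square roots of their eigenvalues. Those are the \emph{guided speeds} of $S$. The \emph{thresholds} of $S$ form the set $\cT_S=\bigcup_{T>S}\cC_T$. Set
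\[
\cH_{S,c}=\ker(\Lambda_S-c|D_y|),\qquad \cH_S^{\rm g}=\bigoplus_{c\in\cC_S}\cH_{S,c},
\]
where $D=-i\nabla$. Thus $g\in\cH_S^{\rm g}$ if and only if $\hat g(\eta)$ lies in the closed span of the eigenfunctions of $L_S(\eta)$ for almost all $\eta$. The outgoing and the incoming \emph{channel spaces} $\cH_S^\pm$ consist of those $g\in\cH_S^{\rm g}$ for which $\hat g(\eta)=0$ when $\pm\eta\notin S$.

\begin{remark}
Let $n=3$. For a filled cell, $\cC_S$ consists of $c_p=\sqrt{(\lambda+2\mu)/\rho}$ and $c_s=\sqrt{\mu/\rho}$. For a face, an eigenfunction is a sum of evanescent modes. At an exterior face and for speeds below $c_s$, the displacement of such a sum determines it, and its traction can vanish only at the Rayleigh speed $c_R$, see, e.g., \cite{SUV}. At higher speeds at most the P mode is evanescent, and it has non-zero displacement and traction. Hence $\cC_S=\{c_R\}$ for a free face and $\cC_S=\emptyset$ for a clamped one. At a welded face we get the Stoneley speed when it exists, and possibly embedded speeds. At an edge we get the speeds of the wedge waves.
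\end{remark}

\subsection{Commutators with vector fields}
Fix a smooth $\zeta$ on $\R$ with $0\le\zeta\le1$, $\zeta(r)=0$ for $r\le2$, and $\zeta(r)=1$ for $r\ge3$. Let $X$ be a smooth real vector field, tangent to all strata and vanishing for $r\le2$. We assume that either $X$ is bounded with all its derivatives, or $X=\zeta(r)x$. Set
\[
M_X=-i\big(X\cdot\nabla+\tfrac12\Div X\big),\qquad
Q_h(u,v)=\int\big((\nabla u\,h):\overline{\sigma(v)}+\sigma(u):\overline{\nabla v\,h}\big)dx,
\]
where $h$ is a real matrix function. Note that $Q_{\rm Id}=2a$.

\begin{lemma}\label{lem_comm}
The group $U_s=e^{isM_X}$ preserves $\cV$, and $a_s(u,v)=a(U_su,U_sv)$ depends smoothly on $s$ as a bounded form on $\cV$, with
\begin{equation}\label{comm1}
\partial_sa_s(u,v)|_{s=0}=Q_{\nabla X}(u,v)+O\Big(\int|\nabla\Div X|\,|\bu||\bv|\,dx\Big).
\end{equation}
If $X$ is bounded and $u,v\in D(L)$, this equals
\begin{equation}\label{comm2}
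i\langle M_Xu,Lv\rangle-i\langle Lu,M_Xv\rangle .
\end{equation}
If in addition $X$ is supported in a closed subcone of $\cO_S\cup\{0\}$, the same holds for $v\in D(L_S)$, with $L_Sv$ in place of $Lv$.
\end{lemma}

\begin{proof}
We have $U_su=(\det\nabla\varphi_s)^{1/2}u\circ\varphi_s$, where $\varphi_s$ is the flow of $X$. The flow is the identity for $r\le2$ and preserves each stratum. Hence it preserves the coefficients and the face conditions. The chain rule and a change of variables give the smoothness and \eqref{comm1}. Next,
\[
(a_s-a)(u,U_{-s}v)=\langle(U_s-1)u,Lv\rangle-\langle Lu,(U_{-s}-1)v\rangle .
\]
Divide by $s$ and let $s\to0$. All terms are integrals over $\supp X$, which gives the last statement.
\end{proof}

\subsection{Local decay}
We call a compact interval $I\subset(0,\infty)$ \emph{regular} if it contains no eigenvalues of $\Lambda$.

\begin{lemma}\label{lem_mourre}
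The operator $L$ has no singular continuous spectrum. Its positive eigenvalues have finite multiplicities and do not accumulate in $(0,\infty)$. A conical medium has no eigenvalues. If $I$ is regular, then for all intervals $I'\subset I$,
\begin{equation}\label{lap}
\|E(I')u\|_*^2\le C|I'|\,\|u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A=M_X$ with $X=\zeta x$. By Lemma~\ref{lem_comm}, $L$ is of class $C^2(A)$, and $i[L,A]-2L$ is a form with compactly supported coefficients. It becomes a compact operator when multiplied by $E(I)$ on both sides. So the Mourre estimate holds on every compact interval in $(0,\infty)$. Mourre's theorem \cite{M}, in the form given in \cite[Chapter~7]{ABG}, gives the first two statements. It also gives a uniform bound for $\langle A\rangle^{-1}(L-\tau^2\mp i\eps)^{-1}\langle A\rangle^{-1}$, $\tau\in I$, $\eps>0$. By Stone's formula, $\|\langle A\rangle^{-1}E(I')\|^2\le C|I'|$.

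By \eqref{cacc} with $b=\min(\jx,R)$ and $R\to\infty$, the operator $\jx(L+1)^{-1}\jx^{-1}$ is bounded from $\cH$ to $\cV$. Hence $\langle A\rangle(L+1)^{-1}\jx^{-1}$ is bounded, and $\|\jx^{-1}E(I')\|^2\le C|I'|$. Now \eqref{cacc} with $b=\jx^{-1}$ gives \eqref{lap}.

In a conical medium, $L$ is unitarily equivalent to $s^2L$ for all $s>0$. Since $\cH$ is separable, there are no positive eigenvalues. Zero is excluded by \eqref{korn}.
\end{proof}

We will use Kato's theorem \cite[Theorem~XIII.25]{RS} in the following form. If $G$ is bounded from $\cV$ to a Hilbert space and $\|GE(I')\|^2\le C|I'|$ for all intervals $I'\subset I$, then
\begin{equation}\label{kato}
\int_\R\|Gu(t)\|^2dt\le2\pi C\|u\|^2,\qquad u\in\Ran E(I).
\end{equation}

\subsection{A virial lemma}
In the next lemma, either the medium is a tangent one and $x=(y,z)$ as above, or it is arbitrary and $z=x$. In both cases $\pi_Z$ is the projection $x\mapsto z$.

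\begin{lemma}\label{lem_vir}
Let $I$ be regular and $u\in\Ran E(I)$. Then
\begin{equation}\label{maxv}
\lim_{R\to\infty}\ \sup_{t\ge1}\|\one_{\{r\ge Rt\}}\bu(t)\|=0 .
\end{equation}
If $t^{-1}\|\one_{\{|z|\le Rt\}}\,z\cdot\nabla u(t)\|\to0$ as $t\to\infty$ for each $R$, then
\[
\frac1T\int_T^{2T}Q_{\pi_Z}(u(t),u(t))\,dt\to0\quad\text{as $T\to\infty$}.
\]
\end{lemma}

\begin{proof}
Let $v\in\cH$ have bounded support and $f\in C_0^\infty(0,\infty)$. Then $e^{-it\Lambda}f(\Lambda)v=\int k(s-t)\cos(s\Lambda)v\,ds$ with a Schwartz function $k$. By the finite speed of propagation, $\|\jx e^{-it\Lambda}f(\Lambda)v\|\le C\langle t\rangle$. Such vectors approximate $u$, which proves \eqref{maxv} for $u(t)$. For the gradient we use \eqref{cacc}.

Take $X=\zeta(r)\theta(|z|/RT)z$, where $\theta$ is smooth, $\theta=1$ on $[0,1/2]$ and $\theta=0$ on $[1,\infty)$. The derivative of $2\re\langle M_Xu(t),\Lambda u(t)\rangle$ is \eqref{comm2} with $u=v=u(t)$. By assumption, this function is $o(T)$ at $t=T$ and at $t=2T$. Both $\nabla X-\pi_Z$ and $\nabla\Div X$ are bounded uniformly in $R,T\ge1$, and they vanish unless $r\le3$ or $r\ge RT/2$. Integrate \eqref{comm1} over $[T,2T]$ and divide by $T$. We conclude by letting $T\to\infty$ and then $R\to\infty$, using \eqref{locdec} and \eqref{maxv}.
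\end{proof}

\section{The energy flux along a stratum}\label{sec_flux}

\subsection{Rotations and dilations}
Fix $S\neq\{0\}$ and an orthonormal basis $e_j$ of $Y$. The forms
\[
\partial_{\eta_j}a_S(\eta)(w,w')=i\int\big(w\cdot\overline{\sigma(w')e_j}-\sigma(w)e_j\cdot\overline{w'}\big)dz
\]
are proportional to the components of the energy flux along $Y$, integrated over the cross-section. Comparing with the definition of $Q_h$, we see that
\begin{equation}\label{fiber}
\text{the form $Q_{e_k\otimes e_j}$ has fibers $\eta_k\,\partial_{\eta_j}a_S(\eta)$.}
\end{equation}
For $\eta\ne0$, set
\[
\Phi_S(\eta)=\frac{\eta\cdot\partial_\eta a_S(\eta)}{2|\eta|^2},\qquad
\Theta_j(\eta)=\frac{e_j\otimes\eta-\eta\otimes e_j}{|\eta|^2}.
\]
The $\Theta_j$ are real skew-symmetric $n\times n$ matrices, acting on the values of $w$.

\begin{lemma}\label{lem_sym}
The matrices $\Theta_j$ preserve the domain of $a_S(\eta)$, and
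\begin{equation}\label{rot}
\partial_{\eta_j}a_S(w,w')=2\eta_j\Phi_S(w,w')-a_S(\Theta_jw,w')-a_S(w,\Theta_jw').
\end{equation}
If $L_S(\eta)w=c^2|\eta|^2w$, then $\Phi_S(\eta)(w,w)=c^2\|w\|^2$.
\end{lemma}

\begin{proof}
The rotations $e^{s\Theta_j}$ are the identity on $Z$, so they fix the normals of all faces of the tangent medium. Hence they preserve the face conditions, and by isotropy,
\[
a_S(e^{s\Theta_j}\eta)(e^{s\Theta_j}w,e^{s\Theta_j}w')=a_S(\eta)(w,w').
\]
Differentiate at $s=0$ and use $\Theta_j\eta=e_j-\eta_j\eta/|\eta|^2$ to get \eqref{rot}.

The function $w_s(z)=w(sz)$ is an eigenfunction of $L_S(s\eta)$ with eigenvalue $s^2c^2|\eta|^2$. Therefore,
\[
\big(a_S(s\eta)-a_S(\eta)\big)(w_s,w)=(s^2-1)c^2|\eta|^2\langle w_s,w\rangle .
\]
Divide by $s-1$ and let $s\to1$, noting that $w_s\to w$ in $H^1$.
\end{proof}

\subsection{The flux of approximate solutions}
The next proposition says that $\Phi_S$ behaves as an average of $c^2$ over the open channels. The induction in its proof is modeled on the proof of the Mourre estimate in \cite{FH}.

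\begin{proposition}\label{pr_flux}
Let $\eta\in Y\setminus0$, $\tau>0$, and assume that
\begin{equation}\label{hyp}
\alpha\le c^2\le\beta\quad\text{for all $c\in\cC_S\cup\cT_S$ with $c|\eta|\le\tau$.}
\end{equation}

{\rm(a)} If $\|w_j\|_1$ is bounded and $\varrho(w_j)\to0$ in the fiber over $\eta$, then
\begin{equation}\label{seq}
\alpha\|w_j\|^2-o(1)\le\Phi_S(\eta)(w_j,w_j)\le\beta\|w_j\|^2+o(1).
\end{equation}
If $w_j\to0$ weakly, it is enough to assume \eqref{hyp} for $c\in\cT_S$.

{\rm(b)} If \eqref{hyp} holds on a compact set of such pairs $(\eta,\tau)$, then for every $\eps>0$ there is $C$ such that on that set, for all $w$,
\[
(\alpha-\eps)\|w\|^2-C\varrho(w)^2\le\Phi_S(\eta)(w,w)\le(\beta+\eps)\|w\|^2+C\varrho(w)^2 .
\]
\end{proposition}

\begin{proof}
For a given $S$, (a) implies (b). Indeed, suppose (b) fails with $C=j$ for some $(\eta_j,\tau_j)$ and $w_j$ with $\|w_j\|_1=1$. Then $\varrho(w_j)\to0$, and $\|w_j\|$ stays away from zero by \eqref{ell}. This contradicts (a) at a limit point of $(\eta_j,\tau_j)$.

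We prove (a) by induction on $\dim Z$. It is enough to prove it along weakly convergent subsequences, so let $w_j\to w$ weakly. Then $L_S(\eta)w=\tau^2w$. If $w\ne0$, then $\tau/|\eta|\in\cC_S$, and $w$ satisfies \eqref{seq} by Lemma~\ref{lem_sym}. The cross terms between $w$ and $w_j-w$ tend to zero. So we may assume that $w=0$, and from now on we use \eqref{hyp} for $c\in\cT_S$ only. If $Z=\{0\}$, then $w_j\to0$ and we are done.

Let $Z\ne\{0\}$. By Rellich's theorem and \eqref{cacc}, $w_j\to0$ in $H^1$ on bounded sets. The stars of the strata $T+Y$, $T>S$, of the tangent fan cover $Z\setminus0$. Choose smooth real $\chi_T(z)$ supported in those stars, vanishing near zero, and for $|z|\ge1$ homogeneous of degree zero with $\sum\chi_T^2=1$. Since $\nabla\chi_T\to0$ at infinity, both $\|w_j\|^2$ and $\Phi_S(w_j,w_j)$ are, up to $o(1)$, the sums over $T$ of the same quantities for $v_j=\chi_Tw_j$. Also, $\varrho(v_j)\to0$.

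Fix $T$ and regard $v_j$ as a function in the tangent medium at $T$. Take its Fourier transform in the directions of $T$ orthogonal to $Y$, with dual variable $k$. Then
\[
\int\big\|(L_T(\eta+k)-\tau^2)\hat v_j(k)\big\|_{-1}^2\,dk\to0 .
\]
By \eqref{c0} and \eqref{ell}, there is $R$ such that the part of $v_j$ with $|k|>R$ tends to zero in $H^1$. For $|k|\le R$, apply \eqref{rot} to $T$ at $\eta+k$, in the direction $\eta$. We have $\eta\cdot(\eta+k)=|\eta|^2$, and $\re\langle v,\Theta v\rangle=0$ for skew-symmetric $\Theta$. Hence
\[
\frac{\eta\cdot(\partial a_T)(\eta+k)}{2|\eta|^2}(v,v)=\Phi_T(\eta+k)(v,v)+O\big(\varrho(v)\|v\|_1\big).
\]
The left-hand side is the fiber of $\Phi_S(\eta)$ over $k$. Since $\cC_T\cup\cT_T\subset\cT_S$ and $|\eta+k|\ge|\eta|$, hypothesis \eqref{hyp} holds for $T$ at $(\eta+k,\tau)$. Apply (b) for $T$ with $v=\hat v_j(k)$ and integrate in $k$. As $\eps$ is arbitrary, $v_j$ satisfies \eqref{seq}. It remains to sum over $T$.
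\end{proof}

We denote by $\Phi_S$ also the form with fibers $\Phi_S(\eta)$. Take $\alpha=c_0^2$ in (b), use \eqref{ell}, and integrate in $\eta$. We get the positivity which drives the proof:
\begin{equation}\label{pos}
\Phi_S(w,w)\ge c\|w\|_1^2-C\varrho(w)^2,\qquad c>0 .
\end{equation}
It holds uniformly for $\tau$ in a compact subset of $(0,\infty)$ and for $w\in\cV_S$ with $\hat w$ supported in a fixed compact subset of $Y\setminus0$.

\begin{lemma}\label{lem_closed}
The sets $\cT_S$ and $\cC_S\cup\cT_S$ are closed and countable.
\end{lemma}

\begin{proof}
By induction on $\dim Z$, the set $\cT_S=\bigcup_{T>S}(\cC_T\cup\cT_T)$ is closed. Suppose that distinct $c_j\in\cC_S$ converge to $c\notin\cT_S$. For $|\eta|=1$, the normalized eigenfunctions $w_j$ tend weakly to zero, and $\Phi_S(w_j,w_j)\to c^2$. But Proposition~\ref{pr_flux}(a) applies with $\tau=c$ and some $\beta<c^2$, a contradiction.
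\end{proof}

\subsection{Waves staying close to a stratum}

\begin{proposition}\label{pr_conf}
Let $g\in\cH_S$, $g(t)=e^{-it\Lambda_S}g$, and assume that $\|\one_{\{|z|\ge\eps t\}}g(t)\|\to0$ as $t\to\infty$, for every $\eps>0$. Then $g\in\cH_S^{\rm g}$.
\end{proposition}

\begin{proof}
We may assume $Z\ne\{0\}$. The vectors satisfying the hypothesis form a closed subspace invariant under the groups generated by $D_y$ and $\Lambda_S$, hence under their joint spectral projections. Suppose that it contains $g\ne0$ orthogonal to $\cH_S^{\rm g}$. Then $\hat g(\eta)$ is in the continuous subspace of $L_S(\eta)$ for almost all $\eta$. By Lemma~\ref{lem_closed}, the support of the joint spectral measure of $g$ contains a point $(\eta_0,\tau)$ with $\eta_0\ne0$ and $\tau/|\eta_0|\notin\cT_S$. Choose $\beta$ with $2\gamma:=\tau^2-\beta|\eta_0|^2>0$, such that $c^2\le\beta$ for all $c\in\cT_S$ with $c|\eta_0|\le\tau$.

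We claim that for some $j$, the conditions $|\eta-\eta_0|\le1/j$ and $\|(L_S(\eta)-\tau^2)w\|\le\|w\|/j$ imply
\begin{equation}\label{transv}
a_S(\eta)(w,w)-|\eta|^2\Phi_S(\eta)(w,w)\ge\gamma\|w\|^2-j\|\one_{\{|z|<j\}}w\|^2 .
\end{equation}
Otherwise there are normalized $w_j$ violating \eqref{transv}. They are bounded in $H^1$, so $\|\one_{\{|z|<j\}}w_j\|\to0$, and $w_j\to0$ weakly. By Proposition~\ref{pr_flux}(a) at $\eta_0$, the left-hand side is at least $2\gamma-o(1)$. This contradiction proves the claim.

Replace $g$ by its non-zero spectral projection to a small neighborhood of $(\eta_0,\tau)$. Then \eqref{transv} applies to the fibers of $g(t)$ for all $t$. By \eqref{fiber}, its left-hand side is the fiber of $\frac12Q_{\pi_Z}$. The time average of the last term tends to zero by the RAGE theorem \cite[Theorem~XI.115]{RS} in each fiber, and by dominated convergence. Hence
\[
\liminf_{T\to\infty}\frac1T\int_T^{2T}Q_{\pi_Z}(g(t),g(t))\,dt\ge2\gamma\|g\|^2>0 .
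\]
On the other hand, $\|\one_{\{|z|\ge\eps t\}}\nabla g(t)\|\to0$ for all $\eps$, by \eqref{cacc}. So Lemma~\ref{lem_vir} applies, and the limit is zero.
\end{proof}

\section{Functions adapted to the fan}\label{sec_adm}
Call a real smooth homogeneous function on $\R^n\setminus0$ \emph{admissible} if, near each point of each stratum $S$, it depends only on the orthogonal projection $y=\pi_Sx$ onto the span of $S$. Its gradient is then tangent to all strata. Supports of such functions are taken in $\R^n\setminus0$. For $m$ admissible of degree one, we write
\[
M_m=M_X,\qquad X=\zeta(r)\nabla m .
\]
Let $\Sigma_k$ be the intersection of the unit sphere with the union of the strata of dimension at most $k$. The construction in (a) below is Yafaev's \cite{Y}, with cones in place of subspaces.

\begin{lemma}\label{lem_adm}
{\rm(a)} Let $x_0\in S\setminus0$ and $\eps>0$. There is a positive convex admissible $m$ of degree one such that $|\nabla m-x/r|\le\eps$, and $m$ is a constant multiple of $|y|$ near $x_0$.

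{\rm(b)} Every finite cover of $\R^n\setminus0$ by open cones has a subordinate partition of unity by admissible functions of degree zero.
\end{lemma}

\begin{proof}
(a) Let $p_k(x)=\max\{x\cdot\omega:\omega\in\Sigma_k\cup\{0\}\}$. Those functions are convex, $p_0=0$ and $p_n=r$. For $1>\eps_1>\dots>\eps_n>0$ with $4\eps_k<\eps_{k-1}$, take smooth probability densities $\theta_k$ supported in $(\eps_k,2\eps_k)$, and set
\[
m(x)=\int\max_{1\le k\le n}\big\{(1+s_k)p_k(x)\big\}\prod_k\theta_k(s_k)\,ds .
\]
Then $m$ is convex, homogeneous, and $r\le m\le(1+2\eps_1)r$. Call $k$ \emph{active} at a unit vector $x$ if $(1+2\eps_k)p_k(x)\ge(1+\eps_j)p_j(x)$ for all $j$. Near $x$, the other indices can be dropped from the maximum. If $k$ is active, then $p_k(x)\ge1-2\eps_k$, and for $k\ge2$ also $p_{k-1}(x)\le1-\eps_{k-1}/4$. As $\eps_k\to0$ with $\eps_{k-1}$ fixed, the set of such $x$ shrinks to a compact subset of $\Sigma_k\setminus\Sigma_{k-1}$. Near a point of a $k$-dimensional stratum $T$ we have $p_k=|\pi_Tx|$.

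We can therefore choose the $\eps_k$ successively so that the following holds: if $k$ is active at $x$, then $x\in\cO_T$ and $p_k=|\pi_T\cdot|>0$ near $x$, for some $T$ of dimension $k$. The integral defining $m$ is a smooth function of positive $p_k$, as one sees by taking $(1+s_k)p_k$ as new variables. If $x$ lies in the stratum $T'$, then $x\in\cO_T$ means $T\le T'$, so $|\pi_T\cdot|$ depends on $\pi_{T'}x$ only. Hence $m$ is admissible.

At $x_0/|x_0|$, the only active index is $\dim S$, provided $\eps_1$ is small. Finally, $|\nabla m|\le1+2\eps_1$ by convexity and $\nabla m\cdot x/r\ge1$ by homogeneity, so $|\nabla m-x/r|^2\le8\eps_1$.

(b) It is enough to find, for each $x_0\in S\setminus 0$, a non-negative admissible function which is positive at $x_0$ and supported in a given conic neighborhood of it. The tangent fan at $S$ is the product of $Y$ and a fan in $Z$. Let $m_Z$ be given by (a) for the latter; the proof above works in dimension one as well. Take $b_1(y/|y|)\,b_2(m_Z(z)/|y|)$, with bump functions $b_1$, $b_2$ of small supports, $b_2=1$ near zero. If $Z=\{0\}$, omit the second factor.
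\end{proof}

\section{The radiation estimate}\label{sec_rad}
In this section, $I$ is a fixed regular interval, $\tau\in I$, and $u\in D(L)$. The constants implicit in $\lesssim$ do not depend on $\tau$ and $u$. We measure all errors by
\[
\cE(u)^2=\|(L-\tau^2)u\|\,\|(L+1)u\|+\|u\|_*^2 .
\]
If $\tau\in I'\subset I$ and $u\in\Ran E(I')$, then $\cE(u)^2\lesssim|I'|\,\|u\|^2$ by \eqref{lap}. Therefore, an estimate $\|Gu\|\lesssim\cE(u)$ implies \eqref{kato}.

We say that an operator has \emph{order} $-s$ if it is bounded from $\jx^tL^2$ to $\jx^{t-s}L^2$ for all $t$. A \emph{weight} of order $-s$ is a real Lipschitz function $b$ on $\R^n$ with $|b|+\jx|\nabla b|\lesssim\jx^{-s}$.

\subsection{Small radial momentum}
We use functions of the radial momentum as observables, as in \cite{SS}. Write $x=r\omega$ and $\tilde u(r,\omega)=r^{(n-1)/2}u(r\omega)$. For a function $F$ on $\R$, bounded with all derivatives, define $F^\sharp$ by
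\[
\widetilde{F^\sharp u}=\zeta F(D_r)\zeta\tilde u,
\]
where $\zeta\tilde u$ is extended by zero to $r\in\R$. This operator has order zero. It commutes with functions of $\omega$, in particular with the coefficients, and with taking traces on faces. We have $\widetilde{\nabla u}=\partial_r\tilde u\otimes\omega+r^{-1}\mathcal D\tilde u$, where $\mathcal D$ is a differential operator in $\omega$ alone. Denote by $\nabla'u$ the part of $\nabla u$ given by the second term. Since $[F(D_r),r]=-iF'(D_r)$,
\begin{equation}\label{radcomm}
\begin{split}
\nabla'F^\sharp u&=F^\sharp\nabla'u-ir^{-1}(F')^\sharp\nabla'u,\\
\nabla F^\sharp u&=F^\sharp\nabla u-ir^{-1}(F')^\sharp\nabla'u+Ru .
\end{split}
\end{equation}
Here $R$ contains a factor $\zeta'$, so it has every negative order. In particular, $F^\sharp$ preserves $\cV$.

\begin{lemma}\label{lem_radial}
There is $\kappa>0$ such that $\|r^{-1/2}G^\sharp u\|\lesssim\cE(u)$ for every real $G\in C_0^\infty(-\kappa,\kappa)$.
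\end{lemma}

\begin{proof}
Let $F$ be real with $F'=G^2$. We have
\[
a(u,F^\sharp u)-a(F^\sharp u,u)=2i\im\langle(L-\tau^2)u,F^\sharp u\rangle=O(\cE(u)^2).
\]
By \eqref{radcomm}, this gives
\[
\re\int\sigma(u):\overline{r^{-1}(G^2)^\sharp\nabla'u}\,dx=O(\cE(u)^2).
\]
Set $B=r^{-1/2}G^\sharp$ and $w=Bu$. The operator $B^*B-r^{-1}(G^2)^\sharp$ has order $-2$. By \eqref{radcomm}, $B$ and $B^*$ commute with $\nabla$ and $\nabla'$ up to operators of order $-3/2$ applied to $\bu$. It follows that
\[
\re\int\sigma(w):\overline{\nabla'w}\,dx=O(\cE(u)^2),\qquad\varrho(w)\lesssim\cE(u).
\]
Moving $G(D_r)$ to the left in $\tilde w$, we also get $\|\partial_r\tilde w\|\le\kappa\|w\|+C\|u\|_*$. Hence
\[
a(w,w)\le C_1\|w\|_1\big(\kappa\|w\|+C\|u\|_*\big)+C\cE(u)^2,
\]
where $C_1$ depends on the medium only. If $C_0C_1\kappa<1/2$, the second inequality in \eqref{ell} yields $\|w\|_1\lesssim\cE(u)$.
\end{proof}

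\subsection{Small and large tangential momenta}\label{sec_tang}
Let $\delta>0$ be a small number, fixed in Lemma~\ref{lem_tang} below. A \emph{chart} at $x_0\in S\setminus0$ is an open conic neighborhood $\Gamma$ of $x_0$ with $\bar\Gamma\setminus0\subset\cO_S\cap\{|z|<\delta r\}$. Set $\Gamma'=\Gamma\cap\{r\ge4\}$. Functions supported in $\Gamma'$ are regarded as functions in the tangent medium at $S$.

A \emph{multiplier} is an operator $\phi(D_y)$ with $\phi$ smooth and constant outside a compact set. Scalar multipliers commute with $\nabla$, with the coefficients of the tangent medium, and with $L_S$. They have order zero. If $b$ is a weight of order $-s$, then $[b,\phi(D_y)]$ has order $-s-1$. This follows from Schur's test, since its kernel is $b(y,z)-b(y',z)$ times a Schwartz function of $y-y'$. If $b$ is a weight of order $-1/2$ supported in $\Gamma'$, then by the Leibniz rule,
\begin{equation}\label{quasi}
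\big\|(L_S-\tau^2)\phi(D_y)bu\big\|_{-1}\lesssim\cE(u).
\end{equation}

\begin{lemma}\label{lem_tang}
The following holds for all sufficiently small $\delta$. Let $\Gamma$ be a chart, let $b$ be a weight of order $-1/2$ supported in $\Gamma'$, and let $\phi$ be a multiplier supported either in $|\eta|\le\delta$ or in $|\eta|\ge1/\delta$. Then
\[
\|\phi(D_y)bu\|_1\lesssim\cE(u).
\]
\end{lemma}

\begin{proof}
Let $w_0=\phi(D_y)bu$. By \eqref{ell} and \eqref{quasi},
\begin{equation}\label{w0}
\|w_0\|_1\le C_0\|w_0\|+C\cE(u).
\end{equation}
In the second case $\|w_0\|\le\delta c_0^{-1}\|w_0\|_1$ by \eqref{c0}, which is enough.

In the first case, take a weight $\chi_1$ of order zero with $0\le\chi_1\le1$, equal to one on $\Gamma'$, and supported in the part $r\ge3$ of a larger chart. Set $P=\chi_1\phi(D_y)b$ and $w=Pu$. Then $w-w_0=[\chi_1,\phi(D_y)]bu$, so $\|w-w_0\|\lesssim\|u\|_*$. Since $|z|<\delta r$ on $\supp\chi_1$ and $|\eta|\le\delta$ on $\supp\phi$,
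\[
\|D_r\tilde w\|\le C_2\delta\|w_0\|_1+C\|u\|_*,
\]
where $C_2$ depends on the medium only. Take $G$ as in Lemma~\ref{lem_radial}, with $0\le G\le1$ and $G=1$ on $[-\kappa/2,\kappa/2]$. Then
\[
\|w\|\le\|G(D_r)\tilde w\|+2\kappa^{-1}\|D_r\tilde w\|.
\]
If $4C_0C_2\delta<\kappa$, these inequalities and \eqref{w0} reduce the lemma to the bound $\|G(D_r)\tilde w\|\lesssim\cE(u)$.

Regard $P$ as an operator on functions of $(r,\omega)$, $r\in\R$. Then
\[
G(D_r)\tilde w=P\,\widetilde{G^\sharp u}+[G(D_r),P]\zeta\tilde u .
\]
The first term is $O(\cE(u))$ by Lemma~\ref{lem_radial}. In the $x$ variables, $iD_r=r^{-1}x\cdot\nabla+(n-1)/(2r)$. The commutator rule above shows that $[D_r,P]v$ is an operator of order $-3/2$ applied to $\bv|_{r\ge4}$. For $\tilde v=e^{isD_r}\zeta\tilde u$, which is a translate in $r$, its norm is therefore at most $C\langle s\rangle^3\|u\|_*$. By Duhamel's formula,
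\[
\|[e^{isD_r},P]\zeta\tilde u\|\lesssim\langle s\rangle^4\|u\|_* .
\]
Integrate this against the Schwartz function $\hat G(s)$ to finish the proof.
\end{proof}

We call $\|u\|_*$, and the seminorms estimated in Lemma~\ref{lem_tang}, \emph{negligible}.

\subsection{Intermediate tangential momenta. The commutator in a chart}
Fix a chart $\Gamma$ at a point of $S$, and real multipliers with
\[
\phi_0^2+\psi^2+\phi_\infty^2=1,
\]
where $\phi_0$ is supported in $|\eta|\le\delta$, $\phi_\infty$ is supported in $|\eta|\ge1/\delta$, and $\psi\in C_0^\infty(Y\setminus0)$. Let $\chi$ be a weight of order zero supported in $\Gamma'$. For a $Y$-valued weight $V$ of order $-1/2$, set
\[
G_Vu=\sum_k\psi(D_y)D_{y_k}(V_k\chi u)\in\cV_S .
\]
Note that $\sum_k D_{y_k}(V_k\chi u)=-i\chi\,V\cdot\nabla u+O(\|u\|_*)$ in $L^2$. Together with Lemma~\ref{lem_tang}, \eqref{ell} and \eqref{quasi}, this gives
\begin{equation}\label{equiv}
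\|\chi\,V\cdot\nabla u\|\lesssim\|G_Vu\|+\cE(u),\qquad\|G_Vu\|_1\lesssim\|\chi\,V\cdot\nabla u\|+\cE(u).
\end{equation}

\begin{lemma}\label{lem_normal}
Let $h=\sum_lV^l\otimes W^l$, a finite sum with $Y$-valued weights $V^l$, $W^l$ of order $-1/2$. There is an operator $K$ of order $-1$, such that $K$ and $K^*$ act within $\Gamma'$ and preserve $\cV$, and
\[
Q_{\chi^2h}(u,v)+a(Ku,v)-a(u,K^*v)=2\sum_l\Phi_S(G_{V^l}u,G_{W^l}v)+R(u,v).
\]
Here $|R(u,v)|$ is bounded by a finite sum of products of a negligible seminorm of $u$ and one of $v$. The same formula holds when $v$ belongs to another medium which agrees with the given one in the chart.
\end{lemma}

\begin{proof}
Write $\equiv$ for equality modulo $O(\|u\|_*\|v\|_*)$. Each form below is the $L^2$ pairing of $\bv$ with an operator applied to $\bu$. That operator is a sum of products of weights, multipliers, and bounded matrices depending on $z$ only, of total order $-1$. Moving a weight past a multiplier or past $\nabla$ produces an error of order $-2$, so it does not change the form modulo $\equiv$. In particular,
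\[
Q_{\chi^2h}(u,v)\equiv\sum_{k,j}Q_{e_k\otimes e_j}(h_{kj}\chi u,\chi v).
\]
By \eqref{fiber} and \eqref{rot}, the fiber of $Q_{e_k\otimes e_j}$ is
\[
(\phi_0^2+\phi_\infty^2)\,\eta_k\partial_{\eta_j}a_S+2\psi^2\eta_k\eta_j\Phi_S-\psi^2\eta_k\big(a_S(\Theta_j\cdot,\cdot)+a_S(\cdot,\Theta_j\cdot)\big).
\]
The first part contributes, modulo $\equiv$, the terms
\[
Q_{e_k\otimes e_j}\big(\phi(D_y)V_k^l\chi u,\ \phi(D_y)W_j^l\chi v\big),\qquad\phi=\phi_0,\phi_\infty,
\]
which we include in $R$. The second part contributes $2\sum_l\Phi_S(G_{V^l}u,G_{W^l}v)$. For the third one, let $B_{kj}$ be the matrix multiplier with symbol $\psi^2\eta_k\Theta_j(\eta)$. It preserves $\cV_S$ by Lemma~\ref{lem_sym}, and $B_{kj}^*=-B_{kj}$. So the third part contributes $-a(Ku,v)+a(u,K^*v)$, with $K=\sum\chi h_{kj}B_{kj}\chi$.
\end{proof}

\subsection{The estimate}
For a stratum $S$ and $y\in Y\setminus0$, let $\Pi(y)$ be the orthogonal projection onto $Y\cap y^\perp$. Then $\nabla u\,\Pi(y)$ consists of the derivatives of $u$ which are tangent to $S$ and orthogonal to the radial direction.

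\begin{proposition}\label{pr_rad}
Every $x_0\in S\setminus0$ has a conic neighborhood $\Gamma_0$ such that
\[
\int_{\Gamma_0\cap\{r>5\}}r^{-1}|\nabla u\,\Pi(y)|^2dx\lesssim\cE(u)^2 .
\]
\end{proposition}

\begin{proof}
Let $m$ be the convex function in Lemma~\ref{lem_adm}(a). Cover $\R^n\setminus0$ by finitely many charts, in each of which $m$ depends only on the projection onto the span of the corresponding stratum. In such a chart, the range of the Hessian $m''$ lies in that span. Choose weights $\chi$, one for each chart, with $\sum\chi^2=1$ for $r\ge5$.

The square root of a smooth non-negative matrix function is locally Lipschitz \cite[Theorem~5.2.3]{SV}. Hence the columns $V^l$ of $\zeta\sqrt{m''}$ are weights of order $-1/2$. We project them onto the span of the stratum, which does not change them in the chart, and apply Lemma~\ref{lem_normal} in each chart with $W^l=V^l$ and $v=u$.

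In \eqref{comm2} with $v=u$, and in $a(Ku,u)-a(u,K^*u)$, we can replace $L$ by $L-\tau^2$. So both are $O(\cE(u)^2)$. By Lemma~\ref{lem_comm} for $M_m$, we get $\sum_\chi Q_{\chi^2m''}(u,u)=O(\cE(u)^2)$, and therefore
\[
\sum_\chi\sum_l\Phi(G_{V^l}u,G_{V^l}u)=O(\cE(u)^2),
\]
where $\Phi$ is the flux form of the stratum of the chart. By \eqref{pos} and \eqref{quasi}, $\|G_{V^l}u\|_1\lesssim\cE(u)$ for each term. Now \eqref{equiv} gives
\[
\int_{r>5}\big|\nabla u\,\sqrt{m''}\big|^2dx\lesssim\cE(u)^2 .
\]
In a conic neighborhood of $x_0$, $m''$ is a positive multiple of $\Pi(y)/|y|$.
\end{proof}

We can now estimate the commutator for functions $m$ which are not convex.

\begin{proposition}\label{pr_smooth}
Let $m$ be admissible of degree one and supported in $\cO_S$. There is an operator $K$ of order $-1$ such that $J=M_m-iK$ satisfies
\[
|\langle Ju,L_Sv\rangle-\langle Lu,J^*v\rangle|\le\sum_j\|G_ju\|\,\|G_j'v\|,\qquad u\in D(L),\ v\in D(L_S).
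\]
The sum is finite, and $G_j$ and $G_j'$ satisfy \eqref{kato} on $I$, for $\Lambda$ and $\Lambda_S$ respectively.
\end{proposition}

\begin{proof}
The results above apply to both media. We take $\delta$ small enough for both. At a point of a stratum $T\subset\cO_S$ the two media have the same tangent medium. Cover $\supp m$ by finitely many charts contained in $\cO_S$. We take them so small that, in a chart at a point of $T$, Proposition~\ref{pr_rad} holds for both media and $m$ depends on $y=\pi_Tx$ only. By homogeneity, $m''=\Pi m''\Pi$ there. So $m''=\sum_lV^l\otimes W^l$, where
\[
V^l=r^{1/2}m''e_l,\qquad W^l=r^{-1/2}\Pi e_l
\]
take values in the range of $\Pi=\Pi(y)$; we cut them off away from $\Gamma'$. By Proposition~\ref{pr_rad} and \eqref{equiv}, $\|G_{V^l}u\|_1\lesssim\cE(u)$, and the same holds for $G_{W^l}v$ in the tangent medium.

Choose the weights $\chi$ with $\sum\chi^2=1$ on $\supp m\cap\{r\ge5\}$, and let $K$ be the sum of the operators given by Lemma~\ref{lem_normal}. By Lemma~\ref{lem_comm},
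\[
i\langle Ju,L_Sv\rangle-i\langle Lu,J^*v\rangle=\sum_\chi Q_{\chi^2m''}(u,v)+a_S(Ku,v)-a(u,K^*v)+O(\|u\|_*\|v\|_*).
\]
Apply Lemma~\ref{lem_normal}. Every seminorm which appears is bounded by $\cE$, hence it satisfies \eqref{kato}.
\end{proof}

\section{The wave operators. Asymptotic completeness}\label{sec_ac}
We consider $t\to+\infty$. The case $t\to-\infty$ follows by complex conjugation.

\subsection{Comparison with the tangent media}
The limits in the next lemma are wave operators of Deift--Simon type \cite{DS,Y}.

\begin{lemma}\label{lem_DS}
Let $I_0$ be regular, and let $m$ be admissible of degree one and supported in $\cO_S$. Then the limits
\[
\lim_{t\to\infty}e^{it\Lambda_S}M_me^{-it\Lambda}u,\qquad\lim_{t\to\infty}e^{it\Lambda}M_me^{-it\Lambda_S}v
\]
exist for $u\in\Ran E(I_0)$ and $v\in\Ran E_S(I_0)$. The first one lies in $\Ran E_S(I_0)$.
\end{lemma}

\begin{proof}
Let $I$ be any regular interval containing $I_0$ in its interior. By Lemma~\ref{lem_comm} and \eqref{locdec},
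\[
(L_S+1)^{-1}M_mu(t)-M_m(L+1)^{-1}u(t)\to0 .
\]
Iterating and using the Weierstrass theorem, we get $f(\Lambda_S)M_mu(t)-M_mf(\Lambda)u(t)\to0$ for continuous $f$ of compact support. Hence $(1-E_S(I))M_mu(t)\to0$. Let $K$ and $J$ be as in Proposition~\ref{pr_smooth}. Since $Ku(t)\to0$ by \eqref{locdec}, we may replace $M_m$ by $J_I=E_S(I)JE(I)$.

Set $B=\Lambda_SJ_I-J_I\Lambda$. Then $\Lambda_SB+B\Lambda=L_SJ_I-J_IL$, so
\[
B=\int_0^\infty e^{-s\Lambda_S}(L_SJ_I-J_IL)e^{-s\Lambda}ds .
\]
The derivative of $e^{it\Lambda_S}J_Iu(t)$ is $ie^{it\Lambda_S}Bu(t)$. Pair it with a unit vector, and use Proposition~\ref{pr_smooth} and \eqref{kato} for $G_j'$. We get
\[
\Big\|\int_{t_1}^{t_2}e^{it\Lambda_S}Bu(t)\,dt\Big\|\lesssim\sum_j\int_0^\infty\Big(\int_{t_1}^\infty\|G_je^{-s\Lambda}u(t)\|^2dt\Big)^{1/2}ds .
\]
By \eqref{kato} for $G_j$, the integrand is bounded by $Ce^{-s\min I}\|u\|$ and tends to zero as $t_1\to\infty$. So the first limit exists. The proof for the second one is the same, with the two media interchanged.
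\end{proof}

\subsection{Existence of the wave operators}
Let $c>0$ and let $g$ be any $L^2$ function of $(y,z)$. For every bounded $b$ on $\R^n$, continuous away from the origin,
\begin{equation}\label{free}
\big(b(x/t)-b(cD_y/|D_y|)\big)e^{-itc|D_y|}g\to0\quad\text{in $L^2$}.
\end{equation}
For $b(x)=e^{ix\cdot\xi}$ this holds because $t(|\eta+\pi_S\xi/t|-|\eta|)\to\xi\cdot\eta/|\eta|$. By integration and approximation, it holds for continuous $b$ of compact support. Taking $b=1$ near the sphere $r=c$ and $b=0$ near the origin, we see that the other values of $b$ do not matter. This proves \eqref{free} in general.

Let $m$ be admissible of degree one and supported in $\cO_S$. For $\eta\in Y\setminus0$ we have $\nabla m(\eta)\in Y$ and $\nabla m(\eta)\cdot\eta=m(\eta)$, and $m(\eta)=0$ unless $\eta\in S$. Apply \eqref{free} to $b=\nabla m$ and to the derivatives of $g\in\cH_{S,c}$, and sum over $c$. We get
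\begin{equation}\label{Mg}
M_me^{-it\Lambda_S}g-e^{-it\Lambda_S}m(D_y)g\to0,\qquad g\in\cH_S^{\rm g}\cap\Ran E_S(I),
\end{equation}
for compact $I$, and $m(D_y)g\in\cH_S^+$.

\begin{lemma}\label{lem_W}
The limits
\begin{equation}\label{W}
W_S^\pm g=\lim_{t\to\pm\infty}e^{it\Lambda}\one_Se^{-it\Lambda_S}g,\qquad g\in\cH_S^\pm,
\end{equation}
exist and intertwine $\Lambda_S$ and $\Lambda$. For each sign, the $W_S^\pm$ are isometries into $\cH_{\rm ac}$ with mutually orthogonal ranges.
\end{lemma}

\begin{proof}
Consider $g\in\cH_{S,c}$ with $\hat g$ supported in a compact subset of $S\setminus0$ on which $c|\eta|$ belongs to a regular interval. By Lemma~\ref{lem_mourre}, such vectors span a dense subspace of $\cH_S^+$. By Lemma~\ref{lem_adm}, there is an admissible $m$ of degree one, supported in $\cO_S$ and positive on $\supp\hat g$. Existence follows from \eqref{Mg} and Lemma~\ref{lem_DS}, applied to $m(D_y)^{-1}g$.

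By \eqref{free}, for finite sums $g$ of such vectors, $e^{-it\Lambda_S}g$ leaves every ball and concentrates in every conic neighborhood of $\supp\hat g$. This proves that $W_S^+$ is an isometry. It also proves the orthogonality, because distinct strata are disjoint. The intertwining follows from \eqref{W}, and $\Lambda_S$ is absolutely continuous by Lemma~\ref{lem_mourre}.
\end{proof}

\subsection{Completeness}

\begin{theorem}\label{thm}
Consider a medium in $\R^n$, $n\ge2$, as in Section~\ref{sec_med}. Then the wave operators \eqref{W} exist, are isometric, and for each sign,
\[
\cH=\cH_{\rm pp}\oplus\bigoplus_{S\ne\{0\}}W_S^\pm\cH_S^\pm ,
\]
where $\cH_{\rm pp}$ is the closed span of the eigenfunctions of $L$. If the medium is conical, then $\cH_{\rm pp}=\{0\}$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem_mourre} and \ref{lem_W}, we need to show that the orthogonal complement of the ranges in $\cH_{\rm ac}$ is trivial. It is invariant under the spectral projections of $\Lambda$. So let $I$ be regular, and let $u\in\Ran E(I)$ be orthogonal to all ranges. We claim that
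\begin{equation}\label{claim}
M_mu(t)\to0\quad\text{for every admissible $m$ of degree one.}
\end{equation}
We prove this for $m$ vanishing near $\Sigma_{k-1}$, by descending induction on $k$. For $k=n+1$ we have $m=0$, and the case $k=1$ is \eqref{claim}, since $\Sigma_0$ is empty.

Assume the claim for functions vanishing near $\Sigma_k$, and let $m$ vanish near $\Sigma_{k-1}$. The support of $m$ is covered by the stars of the $k$-dimensional strata and by the complement of the cone over $\Sigma_k$. By Lemma~\ref{lem_adm}(b), we may assume that $m$ is supported in $\cO_S$ with $\dim S=k$. By Lemma~\ref{lem_DS}, there is $g\in\Ran E_S(I)$ with
\[
M_mu(t)-g(t)\to0,\qquad g(t)=e^{-it\Lambda_S}g .
\]
Given $\eps>0$, use Lemma~\ref{lem_adm}(b) again to write $m=m_1+m_2$, where $m_1$ is supported in $|z|<\eps r$ and $m_2$ is supported in $\cO_S\setminus Y$. The latter set does not meet $\Sigma_k$, so $M_{m_2}u(t)\to0$. Therefore, $\|\one_{\{|z|\ge\eps r\}}g(t)\|\to0$ for every $\eps$. By \eqref{maxv}, $g$ satisfies the hypothesis of Proposition~\ref{pr_conf}, and so $g\in\cH_S^{\rm g}$. Now \eqref{Mg} gives
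\[
\|g\|^2=\lim_{t\to\infty}\langle M_mu(t),g(t)\rangle=\lim_{t\to\infty}\langle u(t),M_mg(t)\rangle=\langle u,W_S^+m(D_y)g\rangle=0 .
\]
This proves \eqref{claim}.

Apply \eqref{claim} to the functions in Lemma~\ref{lem_adm}(a) and use \eqref{locdec}. We get $\limsup\|r^{-1}x\cdot\nabla u(t)\|\le C\eps$ for every $\eps>0$, so this limit is zero. Then Lemma~\ref{lem_vir} applies with $z=x$. Since $Q_{\rm Id}(u(t),u(t))=2\|\Lambda u\|^2$, we conclude that $u=0$.
\end{proof}

\subsection{The Cauchy problem and the energy balance}

\begin{corollary}\label{cor}
Let $u$ solve \eqref{eq} with real Cauchy data $(u_0,u_1)\in\cV\times\cH$ orthogonal to $\cH_{\rm pp}$. Write
\[
u_1-i\Lambda u_0=\sum_SW_S^+g_S,\qquad g_S=\sum_{c\in\cC_S}g_{S,c},\quad g_{S,c}\in\cH_{S,c}\cap\cH_S^+ .
\]
Then \eqref{intro} holds, and
\[
a(u_0,u_0)+\|u_1\|^2=\sum_S\sum_{c\in\cC_S}\|g_{S,c}\|^2 .
\]
The scattering operator $\big((W_T^+)^*W_S^-\big)_{T,S}$ is unitary from $\bigoplus\cH_S^-$ to $\bigoplus\cH_T^+$.
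\end{corollary}

\begin{proof}
For $f=u_1-i\Lambda u_0$ we have $u_t=\re e^{-it\Lambda}f$ and $\|f\|^2=a(u_0,u_0)+\|u_1\|^2$. Apply Theorem~\ref{thm}.
\end{proof}

By continuity, the corollary extends to all Cauchy data in the completion with respect to the energy norm, and then every family $g_{S,c}$ with finite $\sum\|g_{S,c}\|^2$ occurs. By \eqref{free}, the term $g_{S,c}$ concentrates where $x/t\in S$ and $|x|=ct$, to leading order in $t$. In particular, the kinetic energy of the head waves, which fill the regions between those fronts, tends to zero.

\begin{remark}
The theorem gives no rate of convergence. Flatness of the faces and homogeneity of the materials outside a ball are used in Lemma~\ref{lem_sym} in an essential way. Cones with curved faces, and faces with coatings of finite thickness, are not covered.
\end{remark}

\end{document}
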